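# A Spectral Algorithm for Mean Estimation with Sharp Sub-Gaussian Constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ i.i.d. samples of a random vector in $\mathbb R^d$ with finite covariance $\Sigma$, the spectral algorithm of Lei, Luh, Venkat and Zhang estimates the mean to within a large constant times the Gaussian confidence radius $\sqrt{\operatorname{Tr}\Sigma/n}+\sqrt{2\|\Sigma\|\log(1/\delta)/n}$. The best possible constant in front of each term has remained open, even for inefficient estimators.

We show that both constants equal one. For $n\gg\log(1/\delta)$, our estimator attains $1+\varepsilon$ times the Gaussian radius whenever either term dominates the other. It is deterministic and needs no information about $\Sigma$. For fixed $\varepsilon$ it keeps the running time $O(nd)+\widetilde O(d\log^2(1/\delta))$. This determines the two constants studied by Gupta, Hopkins and Price (COLT '24).

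The main ingredient is an exact inequality for sample weights that trade the spectral norm of the second moment against empirical likelihood.

## 1 Introduction

Let $X_1,\dots,X_n$ be i.i.d. vectors in $\mathbb R^d$ with mean $\mu$ and covariance $\Sigma$. If they are Gaussian, then with probability at least $1-\delta$ their average is within distance

$$
r_\delta=r_{\rm tr}+r_{\rm op},\qquad r_{\rm tr}=\sqrt{\frac{\operatorname{Tr}\Sigma}{n}},\qquad r_{\rm op}=\sqrt{\frac{2\|\Sigma\|\log(1/\delta)}{n}} \tag{1}
$$

of $\mu$. For heavy-tailed data the average can be far worse, but Lugosi and Mendelson [LM19] showed that radius $O(r_\delta)$ is always achievable. A constant factor in the radius costs its square in the number of samples. We therefore ask:

*Can a fast algorithm match the Gaussian radius, leading constant included, assuming only a finite covariance?*

There are two constants to determine. Following [GHP24], let $c_\delta$ be the best factor in front of $r_\delta$ when $r_{\rm op}\gg r_{\rm tr}$, and let $c_d$ be the best factor when $r_{\rm tr}\gg r_{\rm op}$. In both cases $n\gg\log(1/\delta)$. Neither constant is below one: the average is minimax for Gaussian data, and (1) is asymptotically its exact quantile in these two regimes.

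**Leading constants.** In dimension one, $c_\delta=1$. Catoni [Cat12] proved this for known variance, and Lee and Valiant [LV21] for unknown variance. In higher dimensions one can intersect one-dimensional confidence intervals over all directions [CG17] and output the center of the smallest enclosing ball. This loses Jung's factor $\sqrt{2d/(d+1)}$. Gupta, Hopkins and Price [GHP24] improved the bound to $c_\delta\le(1-\tau)\sqrt{2d/(d+1)}$ for a small absolute $\tau>0$, given a bound on $\|\Sigma\|$ and $\log(1/\delta)\gg d\ge2$. For the other term, Lee and Valiant [LV22] obtained the factor $1+o(1)$ under the stronger condition $\operatorname{Tr}\Sigma/\|\Sigma\|\gg\log^2(1/\delta)$.

**Computational considerations.** Hopkins [Hop20] first achieved radius $O(r_\delta)$ in polynomial time, and Cherapanamjeri, Flammarion and Bartlett [CFB19] gave a faster descent method. Lei, Luh, Venkat and Zhang [LLVZ20] reached time $O(nd)+\widetilde O(d\log^2(1/\delta))$ with a randomized spectral algorithm. Comparable bounds appear in [DL22, HLZ20]. All of these guarantees lose a large constant factor in the radius.

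**Our result.** We show that $c_\delta=c_d=1$, at essentially the same computational cost.

**Theorem 1.1.** *There is an absolute constant $C$ with the following property. Let $\varepsilon,\delta\in(0,1/2]$, $k=\log(1/\delta)$ and $n\ge\varepsilon^{-C}k$. A deterministic algorithm, given only $\varepsilon$, $\delta$ and the samples, outputs $\widehat\mu$ such that with probability at least $1-\delta$,*

$$
\|\widehat\mu-\mu\|\le(1+\varepsilon)\,r_\delta+\varepsilon^{-C}\min\{r_{\rm tr},r_{\rm op}\}.
$$

*Its running time is $O(nd)+k^2d\,(\varepsilon^{-1}\log(k+2))^{C}$.*

Taking $\varepsilon=1/2$ recovers the guarantee of [LLVZ20] for i.i.d. data, without randomization. For small $\varepsilon$, the theorem removes the Jung factor entirely. It also weakens the condition of [LV22] to $\operatorname{Tr}\Sigma/\|\Sigma\|\gg\log(1/\delta)$, which is the whole range in which the trace term dominates.

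When $r_{\rm tr}$ and $r_{\rm op}$ are comparable, Theorem 1.1 gives only a constant factor. In that window (1) is not tight even for Gaussians, and we do not determine the optimal radius. With known moment bounds, however, we attain (1) exactly in part of the window.

**Theorem 1.2.** *Suppose we are given a point $x_0$ and positive numbers $\sigma^2\ge\|S\|$ and $T\ge\operatorname{Tr}S$, where $S=\mathbb E(X-x_0)(X-x_0)^\top$. For every $n$ and $\delta\in(0,1)$, a one-pass polynomial-time estimator satisfies, with probability at least $1-\delta$,*

$$
\|\widehat\mu-\mu\|\le\sqrt{c_0T/n}+\sqrt{2\sigma^2\log(1/\delta)/n}.
$$

*Here $c_0=1$ if $T\le\frac2{25}\sigma^2\log(1/\delta)$, and $c_0=8/3$ otherwise.*

The theorem of [LLVZ20] also tolerates $j\approx18\log(1/\delta)$ adversarial points. No estimator with the sharp constant can do so. Such robustness forces the output $0$, with probability $1-\delta$, whenever at most $j$ points are nonzero. On Bernoulli$(j/2n)$ samples, the error is then at least $j/2n\approx3\sqrt{\|\Sigma\|\log(1/\delta)/n}$ with probability at least $(1-\delta)/2$.

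**Other related works.** Reweighting samples to reduce a spectral norm is standard in robust statistics [CDG19]. It was connected to heavy tails in [DL22, DKP20, HLZ20], and our certificates are a refinement of the stability conditions used there. Our penalty on weights is Owen's empirical likelihood [Owe88]. Van Parys and Zwart [vPZ25, vPZ26] use relative entropy and convex duality for heavy-tailed estimation in one dimension.

**Technical overview.** We charge $\kappa(w)=\sum_i(w_i-1-\log w_i)$ for using weights $w$. With a budget $h\approx\log(1/\delta)$, we minimize

$$
\Big\|\sum_iw_iz_iz_i^\top\Big\|\Big/\big(h-\kappa(w)\big)^3 .
$$

The key lemma compares the minimizer with any other reweighting of cost at most $h$. If the second moment of that reweighting has norm $b$, the two weighted sums differ by at most $\sqrt{2hb}$. This holds in every direction at once, so no enclosing ball is needed. The exponent $3$ makes the minimizer discard weight $(h-\kappa)/3$. This parallels the one-dimensional estimator of [LV21], which discards weight $\frac13\log(1/\delta)$.

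Next we show that, with probability $1-\delta$, some reweighting of cost about $\log(1/\delta)$ has nearly the population's mean and no larger a second moment, up to lower-order terms. We condition on failure, as in Marton's transportation argument [Mar86], and weight the samples by likelihood ratios. The barrier method of [BSS12] controls the second moment without logarithmic losses.

These two steps give $c_\delta=1$. For $c_d=1$ we also prune points of large norm, as in [LV22], at a radius read off from the minimizer.

**Organization.** Section 2 states the structural property of the data, and Section 3 gives the descent procedure. Section 4 proves the key lemma. Section 5 covers computation and pruning, and assembles the algorithm. The remaining proofs are in the appendices.

## 2 Preliminaries and Assumptions

Running times count real arithmetic operations, comparisons and evaluations of elementary functions. All $O(\cdot)$ constants are absolute. Write $\ell(x)=x-1-\log x$.

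A *reweighting* of points $z_1,\dots,z_N\in\mathbb R^d$ is a pair $\pi=(p,\nu)$, where $p\in(0,\infty)^N$ and $\nu$ is a finite nonnegative measure with finite second moments. The measure $\nu$ represents the part of the distribution that the sample missed. Writing $|\nu|$ for its mass, define

$$
\kappa(\pi)=\sum_i\ell(p_i)+|\nu|,\qquad m(\pi)=\sum_ip_iz_i+\int z\,d\nu,\qquad V(\pi)=\sum_ip_iz_iz_i^\top+\int zz^\top d\nu .
$$

A weight vector $w$ is identified with $(w,0)$.

**Definition 2.1 (certificate).** A reweighting $\pi$ is an $(h,\alpha,b)$-*certificate* for $y\in\mathbb R^d$ if $\kappa(\pi)\le h$, $\|m(\pi)-y\|\le\alpha$ and $\|V(\pi)\|\le b$.

The existence of certificates is the only property of the sample used for Theorem 1.1. The following lemma is proved in Appendix C.

**Lemma 2.2 (structural lemma).** *Let $Y_1,\dots,Y_N$ be i.i.d. copies of $Y$. Suppose $\|\mathbb EYY^\top\|\le\sigma^2$, $\mathbb E\|Y\|^2\le T$ and $\|Y\|\le R$, where $\sigma,T>0$ and $R\in(0,\infty]$. Let $k\ge1$ and $0<\varepsilon\le1/10$, and put*

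$$A=\sqrt{NT},\qquad G=\sigma\sqrt{2Nk}.$$

*For each of the following choices, an $(h,\alpha,b)$-certificate for $N\,\mathbb EY$ exists with probability at least $1-e^{-k}$.*

- **(I)** $h=(1+3\varepsilon)k$, $\ \alpha=2\varepsilon^{-3/2}A+2\varepsilon G$, $\ 2kb=(1+3\varepsilon)G^2+2\min\{\varepsilon^{-7}A^2,\ \varepsilon^{-5}R\sqrt k\,A\}$.
- **(II)** *For $R<\infty$:* $h=5\varepsilon^{-3}k$, $\ \alpha=(1+2\varepsilon)A+6G$, $\ kb=2G^2+R\sqrt k\,A$.

## 3 Descent Procedure

As in [CFB19, LLVZ20], we repeatedly center the data at the current guess and move toward the mean. Here each move is a weighted average.

**Definition 3.1 (update).** A weight vector $w$ is an $(h,\varepsilon)$-*update* for $z_1,\dots,z_N$ if $\kappa(w)\le h$ and every reweighting $\pi$ with $\kappa(\pi)\le h$ satisfies

$$
\|m(w)-m(\pi)\|\le(1+\varepsilon)\sqrt{2h\|V(\pi)\|},\qquad\|V(w)\|\le e^7\|V(\pi)\|.
$$

> **Algorithm 1: Descent**$(Z_1,\dots,Z_N;h,\varepsilon)$
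> 1. Among balls that are centered at a data point and contain more than $N/2$ data points, find a smallest one. Let $x$ be its center.
> 2. Repeat $\lceil\log N\rceil+2$ times: compute an $(h,\varepsilon)$-update $w$ for the points $Z_i-x$, and set $x\leftarrow x+\frac1N\sum_iw_i(Z_i-x)$.
> 3. Output $x$.

**Lemma 3.2 (convergence).** *Let $0<\varepsilon\le1/10$, $h\ge2$ and $N\ge36h/\varepsilon^2$. If the points $Z_i-\mu$ have an $(h,\alpha,b)$-certificate for $0$, then the output of Descent satisfies*

$$\|x-\mu\|\le(1+4\varepsilon)\big(\alpha+\sqrt{2hb}\big)/N .$$

The proof is in Appendix D. Applied to bucket means together with certificate (I), the lemma already gives error $(1+O(\varepsilon))r_{\rm op}+O(\varepsilon^{-7/2})r_{\rm tr}$.

## 4 Inner Minimization and its Sharp Guarantee

If every $z_i$ is zero, then $w=\mathbf 1$ is an $(h,0)$-update, because $\|m(\pi)\|^2\le|\nu|\,\|V(\pi)\|$. Otherwise we minimize

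$$
\Phi(w)=\log\|V(w)\|-3\log\big(h-\kappa(w)\big)\quad\text{over }\{w:\kappa(w)<h\}.
$$

A minimizer exists. Indeed, $\{\kappa\le h\}$ is a compact subset of $(0,\infty)^N$, and $\Phi\to\infty$ as $\kappa\to h$.

**Lemma 4.1 (key lemma).** *Let $h>0$ and let $w$ minimize $\Phi$. Every reweighting $\pi$ with $\kappa(\pi)\le h$ satisfies*

$$\|m(w)-m(\pi)\|^2\le2h\|V(\pi)\|,\qquad\|V(w)\|\le e^3\|V(\pi)\|.$$

*Proof.* Put $a=\|V(w)\|$, $b=\|V(\pi)\|$, $s=\log(b/a)$ and $\lambda=(h-\kappa(w))/3$. Define

$$
D=D(w,\pi)=\sum_iw_i\,\ell(p_i/w_i)+|\nu|,\qquad U(s)=1+\frac{\sinh s-s}{\cosh s-1},\quad U(0)=1 .
$$

Lemma B.2 gives $\|m(w)-m(\pi)\|^2\le2bD/U(s)$. It therefore suffices to prove that $s\ge-3$ and $D\le hU(s)$.

*Optimality conditions.* Since $\log x\le x-1$, the vector $w$ also minimizes the convex function $\|V(\cdot)\|/a-3\log(h-\kappa(\cdot))$. So there is a matrix $M\succeq0$ with $\operatorname{Tr}M=1$ and $\operatorname{Tr}(MV(w))=a$ such that

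$$
1/w_i=1+(\lambda/a)\,z_i^\top Mz_i\quad\text{for all }i. \tag{2}
$$

Put $\xi_i=1-w_i\in[0,1)$. By (2),

$$\sum_i\xi_i=\lambda,\qquad\sum_i\xi_i\frac{p_i}{w_i}=\frac\lambda a\sum_ip_iz_i^\top Mz_i\le\lambda e^s.$$

Sum the identity $w_i\ell(p_i/w_i)=\ell(p_i)-\ell(w_i)+\xi_i\log(p_i/w_i)$ and apply Jensen's inequality. This gives

$$
0\le D\le\kappa(\pi)-\kappa(w)+\lambda s. \tag{3}
$$

With $t=\kappa(w)/h\in[0,1)$, it follows that

$$
D/h\le(1-t)(1+s/3). \tag{4}
$$

In particular $s\ge-3$. For $s\le0$ we are done, since $U(s)\ge1+s/3$ by Fact B.1.

*A second bound on $D$.* For $\eta>0$, maximizing over $p$ gives

$$
w_i\ell(p/w_i)-(1+\eta)\ell(p)\le\Psi_\eta(\xi_i),\qquad\Psi_\eta(\xi)=(\eta+\xi)\log(1+\xi/\eta)+(1-\xi)\log(1-\xi),
$$

with equality at $p=1+\xi_i/\eta$. Hence

$$
D\le(1+\eta)h+\sum_i\Psi_\eta(\xi_i). \tag{5}
$$

*The case $0<s\le2.8$.* We have $\Psi_\eta(0)=\Psi_\eta'(0)=0$ and

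$$\Psi_\eta''(\xi)=\frac1{\eta+\xi}+\frac1{1-\xi}\le\frac{1+1/\eta}{(1-\xi)^2}.$$

Thus $\Psi_\eta(\xi)\le(1+1/\eta)\ell(1-\xi)$. Optimizing $\eta$ in (5) yields $D/h\le(1+\sqrt t)^2$.

Let $x=(6+2s)/(6+s)$. If $D/h>x^2$, then $\sqrt t>x-1$, and (4) gives $D/h<x(2-x)(1+s/3)=x^2$, a contradiction. So $D/h\le x^2$. The inequality $x^2\le1+10s/(30+s^2)$ is equivalent to $3s^2+2s\le30$, which holds here. Fact B.1 now gives $D/h\le U(s)$.

*The case $s>2.8$.* Take $\eta=1/3$. The first summand of $\Psi_{1/3}$ is convex and vanishes at $0$, so it is at most $(\frac43\log4)\xi\le1.85\,\xi$. Expanding the second summand,

$$
\Psi_{1/3}(\xi)\le0.85\,\xi+\sum_{j\ge2}\frac{\xi^j}{j(j-1)}\le\Big(0.85+\frac3{10}+\frac1{30}\Big)\xi+\frac25\sum_{j\ge2}\frac{\xi^j}j\le\frac25\big(3\xi+\ell(1-\xi)\big).
$$

Since $3\lambda+\kappa(w)=h$, inequality (5) gives $D/h\le\frac43+\frac25<1.734$. By Fact B.1, $U(s)\ge U(2.8)>1.739$. ∎

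By the triangle inequality, any two reweightings of the same points with cost at most $h$ satisfy

$$
\|m(\pi)-m(\pi')\|\le\sqrt{2h}\,\big(\|V(\pi)\|^{1/2}+\|V(\pi')\|^{1/2}\big). \tag{6}
$$

An approximate minimizer is also enough.

**Lemma 4.2.** *Let $0<\varepsilon\le1$. If $\Phi(w')\le\min\Phi+\varepsilon^2/400$, then $w'$ is an $(h,\varepsilon)$-update.*

*Proof.* Keep the notation above, and put $\tau=\varepsilon^2/400$ and $y=(h-\kappa(w'))/(3\lambda)$. The hypothesis reads $\log(\|V(w')\|/a)\le\tau+3\log y$. Applying (3) to $w'$ gives

$$0\le D(w,w')\le\lambda(\tau-3\ell(y)).$$

Hence $y\le e$, so $\|V(w')\|\le e^4a\le e^7b$. By Lemma B.2,

$$\|m(w)-m(w')\|^2\le2e^4a\lambda\tau\le\tfrac{e^7}3\tau\cdot2hb\le\varepsilon^2\cdot2hb.$$

Lemma 4.1 and the triangle inequality finish the proof. ∎

## 5 Approximating the Inner Minimization

### 5.1 Approximation via conditional gradients

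We replace the spectral norm by a Schatten norm, a device also used for packing problems [JLT20]. Its logarithm is convex and $\ell_\infty$-smooth in the variables $\log w_i$. The minimizer of $\Phi$ lies in an explicit box of width $O(\log N)$ in these variables. The Frank–Wolfe method therefore needs only polylogarithmically many steps.

**Lemma 5.1.** *For $2\le h\le N$ and $0<\varepsilon\le1/10$, an $(h,\varepsilon)$-update can be computed deterministically in time $N^2d\,(\varepsilon^{-1}\log N)^{O(1)}$.*

The algorithm and its proof are in Appendix E.

### 5.2 Pruning

Certificate (II) has the sharp coefficient on $A$, but it needs bounded data. A suitable pruning radius is a small multiple of $(A+G)/\sqrt k$, which is unknown. The first update provides a proxy for this scale. When the proxy is much too small, pruning turns out to be unnecessary.

> **Algorithm 2: Refine**$(Y_1,\dots,Y_N;k,\varepsilon)$, with $h=(1+3\varepsilon)k$
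> 1. Compute an $(h,\varepsilon)$-update $w$ for the $Y_i$, and let $m_1=m(w)$. Compute $x$ with $x/2\le\sqrt{k\|V(w)\|}\le x$. If $x=0$, output $m_1$.
> 2. Let $R$ be the power of two with $R\sqrt k\in(\varepsilon^{14}x/2,\ \varepsilon^{14}x]$.
> 3. Compute an $(h,\varepsilon)$-update for the points $Y_i^R=Y_i\mathbf 1\{\|Y_i\|\le R\}$. Let $m_2$ be its weighted sum.
> 4. Move from $m_1$ toward $m_2$ by the distance $\min\{\|m_2-m_1\|,\ \varepsilon^{-37}x\}$, and output the resulting point.

**Lemma 5.2.** *Let $\varepsilon$ be below a small absolute constant, and let $k\ge2$ and $N\ge2k$. In the setting of Lemma 2.2 with $R=\infty$, with probability at least $1-e^{-k}/(2\varepsilon)$ the output $\widehat m$ of Refine satisfies*

$$
\|\widehat m-N\,\mathbb EY\|\le(1+O(\varepsilon))(A+G)+O(\varepsilon^{-52})\min\{A,G\}. \tag{7}
$$

The proof is in Appendix F. We have not optimized the exponents.

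### 5.3 Putting it together

The final algorithm (Appendix A) forms $\varepsilon^{-O(1)}\log(1/\delta)$ bucket means. It runs Descent on an $\varepsilon$ fraction of them to obtain a center, and then runs Refine on the others. The center is accurate enough that second moments about it can replace covariances in (7). Appendix G gives the details and proves Theorem 1.1.

## 6 Conclusion and Discussion

When either term of the Gaussian radius dominates, heavy tails cost nothing to leading order. This holds in every dimension, with unknown covariance, and with a fast deterministic algorithm.

Two questions remain. The first is whether $(1+o(1))r_\delta$ is achievable throughout the window $r_{\rm tr}\asymp r_{\rm op}$. Theorem 1.2 covers only $r_{\rm tr}\le r_{\rm op}/5$, and it needs moment bounds. The second, raised in [LLVZ20], is whether linear time is possible for all $\delta$.

## A Main algorithm description

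> **Algorithm 3: Final algorithm**
> 1. Set $k=\log(1/(\varepsilon\delta))$, $N_0=\lceil\varepsilon^{-106}k\rceil$ and $N=\lceil N_0/\varepsilon\rceil$.
> 2. Form $N+N_0$ disjoint buckets of size $n_0=\lfloor n/(N+N_0)\rfloor$, with means $Z_1,\dots,Z_{N+N_0}$.
> 3. Let $x_0=\text{Descent}(Z_{N+1},\dots,Z_{N+N_0};\ 1.3k,\ 1/10)$.
> 4. Output $x_0+\frac1N\,\text{Refine}(Z_1-x_0,\dots,Z_N-x_0;\ k,\varepsilon)$.

## B Technical facts

Both facts use the identity

$$
\ell(f)=\int_0^1\frac{t(f-1)^2}{1-t+tf}\,dt. \tag{8}
$$

See [NS20] for its use in bounding relative entropy from below by means and variances.

**Fact B.1.** *The function $U$ is positive and increasing. Moreover, $U(s)\ge1+s/3$ for $s\le0$, and $U(s)\ge1+10s/(30+s^2)$ for $s\ge0$.*

*Proof.* By (8) with $f=e^s$,

$$
U(s)=2\int_0^1\frac{t\,dt}{(1-t)e^{-s}+t}, \tag{9}
$$

which is positive and increasing. The function $U-1$ is odd. The two bounds then follow from these expansions, whose coefficients are nonnegative:

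$$
x(\cosh x-1)-3(\sinh x-x)=\sum_{j\ge1}\frac{2j-2}{(2j+1)!}x^{2j+1},
$$

$$
(30+x^2)(\sinh x-x)-10x(\cosh x-1)=\sum_{j\ge2}\frac{2(j-2)(2j-5)}{(2j+1)!}x^{2j+1}.\qquad∎
$$

**Lemma B.2.** *Let $w$ be any weight vector and $\pi$ any reweighting. If $\|V(w)\|\le a$ and $\|V(\pi)\|\le b$ with $a,b>0$, then*

$$\|m(w)-m(\pi)\|^2\le2b\,D(w,\pi)/U(\log(b/a)).$$

*Proof.* For $t\in(0,1)$, Cauchy–Schwarz in the direction of $m(w)-m(\pi)$ gives

$$
\|m(w)-m(\pi)\|^2\le\big((1-t)a+tb\big)\Big(\sum_i\frac{(p_i-w_i)^2}{(1-t)w_i+tp_i}+\frac{|\nu|}t\Big).
$$

Multiply by $t/((1-t)a+tb)$, integrate over $t$, and use (8) and (9). ∎

## C Omitted proof from Section 2

*Proof of Lemma 2.2.* Let $P$ be the law of $Y$ and $S=\mathbb EYY^\top$. Suppose the event $\mathcal F$ that no certificate exists has probability at least $e^{-k}$. (This event is semialgebraic, hence measurable, because $\nu$ can be taken to have $O(d^2)$ atoms.) We construct a certificate for some sample in $\mathcal F$, which is a contradiction.

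Let $Q$ be the law of the sample conditioned on $\mathcal F$. Under $Q$, let $q_t$ be the density with respect to $P$ of $Y_t$ given $Y_1,\dots,Y_{t-1}$, and let $\mathbb E_t$ be the corresponding conditional expectation. With $\phi(q)=q\log q-q+1$, the chain rule for relative entropy gives

$$
\sum_t\mathbb E_Q\int\phi(q_t)\,dP=\log\frac1{\Pr(\mathcal F)}\le k .
$$

Fix parameters $L>1$, $\gamma\in(0,1/2]$ and $\rho,u>0$, to be chosen at the end.

*Step 1: likelihood-ratio weights.* Put $\bar p_t=\min\{1/q_t,L\}$ and $\nu_t=(1-Lq_t)_+P$. Then

$$
\bar p_tq_tP+\nu_t=P. \tag{10}
$$

The quantity $q_t\ell(\bar p_t)+(1-Lq_t)_+$ equals $\phi(q_t)$ where $q_t\ge1/L$. Elsewhere it equals $\phi(q_t)-q_t\log(Lq_t)\le\phi(q_t)+1/(eL)$, and there $\phi(q_t)\ge\phi(1/L)=\ell(L)/L$. Hence

$$
\mathbb E_Q\sum_t\big(\ell(\bar p_t(Y_t))+|\nu_t|\big)\le\Big(1+\frac1{e\,\ell(L)}\Big)k. \tag{11}
$$

*Step 2: a barrier.* Let $S_t=\int\bar p_tq_t\,yy^\top dP\preceq S$, $c=1+3\gamma$ and $B_0=uI$. Recursively, set $\widetilde B_t=B_{t-1}+cS_t$ and

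$$
\zeta_t(y)=\frac{\rho^2}{\gamma^2}\,\bar p_t(y)\|\widetilde B_t^{-1}y\|^2+\frac{\bar p_t(y)\|y\|^2}{\rho^2}\mathbf 1\{\bar p_t(y)\|y\|^2>\rho^2\},
$$

$$
p_t=\frac{\bar p_t(Y_t)}{1+\zeta_t(Y_t)},\qquad B_t=\widetilde B_t-p_tY_tY_t^\top .
$$

Then $p_t\|Y_t\|^2\le\rho^2$ and $p_t\|\widetilde B_t^{-1}Y_t\|^2\le\gamma^2/\rho^2$. So $p_tY_t^\top\widetilde B_t^{-1}Y_t\le\gamma$, and $B_t\succeq(1-\gamma)\widetilde B_t\succ0$.

Take $\pi=(p,\sum_t\nu_t)$. From $B_N\succ0$ and (10),

$$
V(\pi)\preceq uI+c\sum_tS_t+\sum_t(S-S_t)\preceq(u+cN\sigma^2)I. \tag{12}
$$

Put $\theta_t=\operatorname{Tr}(S_t\widetilde B_t^{-2})$. Convexity of $B\mapsto\operatorname{Tr}B^{-1}$ and the Sherman–Morrison formula give, respectively,

$$\operatorname{Tr}\widetilde B_t^{-1}\le\operatorname{Tr}B_{t-1}^{-1}-c\theta_t,\qquad\mathbb E_t\operatorname{Tr}B_t^{-1}\le\operatorname{Tr}\widetilde B_t^{-1}+\frac{\theta_t}{1-\gamma}.$$

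Since $c-1/(1-\gamma)\ge\gamma$, we get $\mathbb E_Q\operatorname{Tr}B_N^{-1}\le d/u-\gamma\sum_t\mathbb E_Q\theta_t$. On the other hand, $B_N\preceq uI+cNS$ implies $\operatorname{Tr}B_N^{-1}\ge d/u-cNT/u^2$. Thus $\sum_t\mathbb E_Q\theta_t\le cNT/(\gamma u^2)$, and

$$
\sum_t\mathbb E_Q\zeta_t(Y_t)\le\Gamma:=\frac{c\rho^2NT}{\gamma^3u^2}+\frac{NT}{\rho^2}\mathbf 1\{LR^2>\rho^2\}.
$$

*Step 3: cost and mean.* We have $\ell(\bar p/(1+\zeta))\le\ell(\bar p)+\zeta$. So (11) gives

$$
\mathbb E_Q\kappa(\pi)\le h_0:=\Big(1+\frac1{e\,\ell(L)}\Big)k+\Gamma .
$$

By (10),

$$
m(\pi)-N\,\mathbb EY=\sum_t\big(p_tY_t-\mathbb E_t[p_tY_t]\big)-\sum_t\int\frac{\zeta_t}{1+\zeta_t}\,y\,\bar p_tq_t\,dP .
$$

The first sum is a martingale under $Q$, with second moment at most $LNT$. By Cauchy–Schwarz, the squared norm of the second sum is at most $N\sigma^2L\sum_t\mathbb E_t\zeta_t(Y_t)$. Therefore

$$
\mathbb E_Q\|m(\pi)-N\,\mathbb EY\|\le\alpha_0:=\sqrt L\,\big(A+\sigma\sqrt{N\Gamma}\big).
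$$

Let $\chi_1,\chi_2>0$ satisfy $1/\chi_1+1/\chi_2\le1$. Then

$$\mathbb E_Q\Big[\frac{\kappa(\pi)}{\chi_1h_0}+\frac{\|m(\pi)-N\,\mathbb EY\|}{\chi_2\alpha_0}\Big]\le1.$$

Together with (12), this shows that some sample in $\mathcal F$ has a $(\chi_1h_0,\ \chi_2\alpha_0,\ u+cN\sigma^2)$-certificate.

*Step 4: parameters.* For (I), take

$$L=1/\varepsilon,\quad\gamma=\varepsilon,\quad\rho^2=\min\Big\{\frac{NT}{\varepsilon^5k},\frac{R^2}\varepsilon\Big\},\quad u=\varepsilon^{-9/2}\rho\sqrt{NT/k},\quad(\chi_1,\chi_2)=(1+\varepsilon,\ 2/\varepsilon).$$

Then $\Gamma\le2\varepsilon^5k$ and $e\,\ell(L)\ge1/\varepsilon$. For (II), take

$$L=1+\varepsilon,\quad\gamma=1/2,\quad\rho^2=2R^2,\quad u=R\sqrt{NT/k},\quad(\chi_1,\chi_2)=(2/\varepsilon,\ 1+\varepsilon).$$

Then $\Gamma=40k$ and $e\,\ell(L)\ge\varepsilon^2/2$. In each case the three resulting parameters are at most those in the statement. This contradicts the definition of $\mathcal F$. ∎

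## D Omitted proof from Section 3

*Proof of Lemma 3.2.* Let $\pi=(p,\nu)$ be the certificate, and put $\Delta_*=(\alpha+\sqrt{2hb})/N$.

Since $\ell(1/2)>1/6$, at most $6h<N/2$ indices have $p_i<1/2$. All other indices satisfy $\|Z_i-\mu\|\le\sqrt{2b}$. The ball in Step 1 thus has radius at most $2\sqrt{2b}$ and contains one of these points. So the initial error is at most $3\sqrt{2b}\le3N\Delta_*$.

Let $N'=\sum_ip_i+|\nu|$. Apply Lemma B.2 with $w=\mathbf 1$, after mapping every point to $1\in\mathbb R$. This gives $(N'-N)^2\le2h\max\{N,N'\}$. Hence $N'\le2N$ and $|N'-N|\le2\sqrt{hN}$.

Now let $x$ be an iterate, $x^+$ the next one, and $\Delta=\|x-\mu\|$. Translating $\pi$ gives a reweighting $\pi_x$ of the points $Z_i-x$. It has the same cost, and $\|V(\pi_x)\|^{1/2}\le\sqrt b+\sqrt{2N}\,\Delta$. Moreover,

$$
N(x^+-\mu)=\big(m(w)-m(\pi_x)\big)+m(\pi)+(N'-N)(\mu-x).
$$

By Definition 3.1,

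$$\|x^+-\mu\|\le(1+\varepsilon)\Delta_*+6\sqrt{h/N}\,\Delta\le(1+\varepsilon)\Delta_*+\varepsilon\Delta.$$

After $\lceil\log N\rceil+2$ steps, the error is at most $\big(\frac{1+\varepsilon}{1-\varepsilon}+3\varepsilon^2\big)\Delta_*\le(1+4\varepsilon)\Delta_*$. ∎

## E Omitted proof from Section 5.1

*Proof of Lemma 5.1.* We may assume that some $z_i\ne0$. Let $w^*$ minimize $\Phi$, and put $a=\|V(w^*)\|$ and $\tau=\varepsilon^2/1600$. By Lemma 4.2, it suffices to minimize $\Phi$ to within $4\tau$.

*Step 1: a box containing the minimizer.* Let $w^{(t)}_i=\min\{1,t/\|z_i\|^2\}$. As a function of $\log t$, the cost $\kappa(w^{(t)})$ is nonincreasing and $N$-Lipschitz. It vanishes at $t=\max_i\|z_i\|^2$, and it exceeds $h$ when $t$ is smaller by a factor $e^{h+1}$. So $O(\log N)$ bisection steps find $t$ with $\kappa(w^{(t)})\in[h-1,h-\frac12]$.

By (2) and the bound $w_i^*\|z_i\|^2\le a$,

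$$w^{(a)}/(1+h)\le w^*\le w^{(a)}.$$

From $\Phi(w^*)\le\Phi(w^{(t)})$ we get $a\le8Nh^3t$. If $a<t$, then considering the largest point shows

$$h>\kappa(w^{(a)})\ge\kappa(w^{(t)})+\log(t/a)-1,$$

so $a\ge e^{-2}t$. Hence $x^*=\log w^*$ lies in the box $\mathcal B$ with center $\log w^{(t)}$ and half-width $H=\log(16Nh^4)$.

*Step 2: a smooth surrogate.* Let $q=\lceil\tau^{-1}\log N\rceil$, and define

$$
g(x)=\tfrac1q\log\operatorname{Tr}V(e^x)^q,\qquad\psi(x)=-3\log(h-\kappa(e^x)),\qquad F=g+\psi .
$$

The function $\psi$, extended by $+\infty$, is convex. Also $\Phi(e^x)\le F(x)\le\Phi(e^x)+\tau$, since $V(e^x)$ has rank at most $N$.

Write $V=V(e^x)$ and $V'=V(e^{x+v})$. The gradient $c=\nabla g(x)$ is the probability vector with entries $c_i=e^{x_i}z_i^\top V^{q-1}z_i/\operatorname{Tr}V^q$. By the inequalities of Jensen and Hölder,

$$
\langle c,v\rangle\le\log\frac{\operatorname{Tr}(V^{q-1}V')}{\operatorname{Tr}V^q}\le g(x+v)-g(x). \tag{13}
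$$

Suppose $\|v\|_\infty\le\beta\le1/q$. Then $V'=V+V^{1/2}KV^{1/2}$ with $\|K\|\le e^\beta-1$. In the expansion of $\operatorname{Tr}V'^q$, Hölder's inequality bounds each term with $j$ copies of $K$ by $\|K\|^j\operatorname{Tr}V^q$. Keeping the linear terms exactly,

$$
\frac{\operatorname{Tr}V'^q}{\operatorname{Tr}V^q}\le e^{q\beta}-q(e^\beta-1)+q\sum_ic_i(e^{v_i}-1)\le1+q\langle c,v\rangle+2q^2\beta^2 .
$$

Therefore

$$
g(x+v)\le g(x)+\langle c,v\rangle+2q\beta^2. \tag{14}
$$

*Step 3: the iteration.* Start at the center of $\mathcal B$, where $F-F(x^*)\le H+3\log(2h)\le2H$. At each step, find $y\in\mathcal B$ that minimizes $\langle c,y\rangle+\psi(y)$ to within $\tau$. Move to $x^+=x+\gamma(y-x)$, where $\gamma=\tau/(8qH^2)$. By (13), (14) and the convexity of $\psi$,

$$
F(x^+)-F(x^*)\le(1-\gamma)\big(F(x)-F(x^*)\big)+2\gamma\tau .
$$

After $\lceil\gamma^{-1}\log(2H/\tau)\rceil$ steps, $F(x)\le F(x^*)+3\tau$. Thus $\Phi(e^x)\le\Phi(w^*)+4\tau$.

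*Step 4: the cost of one step.* The gradient takes $O(N^2d\log q)$ operations by repeated squaring. For $d\le N$ we take powers of $V$. For $d>N$ we use that $c$ is the normalized diagonal of the $q$-th power of the Gram matrix of the vectors $e^{x_i/2}z_i$.

To find $y$, let $y(\lambda)$ minimize $\lambda\langle c,y\rangle+\kappa(e^y)$ over $\mathcal B$. Explicitly, $e^{y_i(\lambda)}$ is the point of its allowed interval nearest to $1-\lambda c_i$. The cost $\kappa(e^{y(\lambda)})$ is continuous and nondecreasing in $\lambda\ge0$, and it is below $h$ at $\lambda=0$. So the equation $3\lambda+\kappa(e^{y(\lambda)})=h$ has a unique root $\lambda_*\in(0,h/3]$. The point $y(\lambda_*)$ satisfies the first-order conditions for minimizing $\langle c,y\rangle+\psi(y)$.

All coordinates in $\mathcal B$ are at least $-h-1-H$. Hence, for $0\le\lambda\le\lambda_*$,

$$\psi(y(\lambda))\le\psi(y(\lambda_*)),\qquad\|y(\lambda)-y(\lambda_*)\|_\infty\le e^{h+1+H}(\lambda_*-\lambda).$$

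So $O(h+H+\log(1/\tau))$ bisection steps suffice, each of cost $O(N)$. ∎

## F Omitted proof from Section 5.2

*Proof of Lemma 5.2.* Let $W=A+G$. Call a vector *good* if it satisfies (7), and note that the good vectors form a ball. Let $\mathcal R$ be the set of powers of two $R$ with $R\sqrt k\in(\varepsilon^{52}W/2,\ \varepsilon^{10}W]$.

Each $Y^R$ obeys the same moment bounds as $Y$. We condition on the existence of certificate (I) for $Y$, and of both certificates for every $Y^R$ with $R\in\mathcal R$. These are $O(\log(1/\varepsilon))$ events, so the failure probability is as claimed.

By Cauchy–Schwarz and Markov's inequality, the pruning bias satisfies

$$
N\|\mathbb EY-\mathbb EY^R\|\le\frac{N\sigma\sqrt T}R\le\frac W{R\sqrt k}\min\{A,G\}. \tag{15}
$$

For $R\in\mathcal R$ this is at most $2\varepsilon^{-52}\min\{A,G\}$. We make two observations.

1. By (I), the weighted sum of any update for $Y$, or for $Y^R$ with $R\in\mathcal R$, has error at most $(1+O(\varepsilon))G+O(\varepsilon^{-7/2})A$, plus the pruning bias. So it is good if $A\le G$.
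2. Let $R\in\mathcal R$, and let $v$ be weights on the $Y_i^R$ with $\kappa(v)\le h$ and $k\|V(v)\|=O(G^2+\varepsilon^5W^2)$. Compare $v$ with certificate (II), using (6) with budget $5\varepsilon^{-3}k$. The error of $m(v)$ is at most $(1+2\varepsilon)A+O(\varepsilon^{-3/2}G+\varepsilon W)$, plus the pruning bias. So it is good if $A\ge G$.

*The vector $m_2$ is good if $x\ge\varepsilon^{38}W$.* By (I) and Definition 3.1, $x=O(\varepsilon^{-7/2}W)\le\varepsilon^{-4}W$. So the radius chosen by Refine lies in $\mathcal R$. By (I) for $Y^R$, the second update meets the hypothesis of observation 2. One of the two observations therefore applies.

*The vector $m_1$ is good if $x\le\varepsilon^{11}W$.* By observation 1 we may assume $A\ge G$. Let $R_1=\max\mathcal R$. Then $\|V(w)\|\le x^2/k\le R_1^2/4$. Every index with $\|Y_i\|>R_1$ thus has $w_i\le1/4$, and so $w_i\le\ell(w_i)$. By Cauchy–Schwarz, these indices contribute at most $\sqrt{h\|V(w)\|}\le2\varepsilon^{11}W$ to $m_1$. Observation 2, applied to $w$ on the points $Y_i^{R_1}$, handles the remaining sum.

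Three cases finish the proof.

- If $x<\varepsilon^{38}W$, the output is within $\varepsilon W$ of the good vector $m_1$.
- If $\varepsilon^{38}W\le x\le\varepsilon^{11}W$, the output lies on a segment between two good vectors.
- If $x>\varepsilon^{11}W$, then $R\sqrt k>\varepsilon^{25}W/2$. Observation 1 and (15) give $\|m_1-m_2\|=O(\varepsilon^{-25}W)\le\varepsilon^{-37}x$. So the output is the good vector $m_2$. ∎

## G Full proof of main theorem

*Proof of Theorem 1.1.* The case $\Sigma=0$ is trivial. It suffices to obtain the factor $1+O(\varepsilon)$ for small $\varepsilon$, and then to rescale $\varepsilon$ by an absolute constant.

We use the parameters of Algorithm 3, so now $k=\log(1/(\varepsilon\delta))$. For large $C$, the hypothesis on $n$ gives $n_0\ge1/\varepsilon$, and hence $Nn_0\ge(1-O(\varepsilon))n$. The bucket means are i.i.d. with mean $\mu$ and covariance $\Sigma/n_0$. Put $r'=\sqrt{2\|\Sigma\|k/n}$.

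By Lemma 2.2(I) and Lemma 3.2, with probability at least $1-e^{-k}$,

$$
\Delta:=\|x_0-\mu\|=O\big(\sqrt{N/N_0}\big)(r_{\rm tr}+r').
$$

Condition on such an $x_0$. The vectors $Y_i=Z_i-x_0$ for $i\le N$ are i.i.d. They satisfy the hypotheses of Lemma 5.2 with

$$\sqrt T=\sqrt{\operatorname{Tr}\Sigma/n_0}+\Delta,\qquad\sigma=\sqrt{\|\Sigma\|/n_0}+\Delta.$$

Since $\sqrt{k/N_0}\le\varepsilon^{53}$,

$$
A/N\le(1+O(\varepsilon))r_{\rm tr}+O(\varepsilon^{53})(r_{\rm tr}+r'),\qquad G/N\le(1+O(\varepsilon))r'+O(\varepsilon^{53})(r_{\rm tr}+r').
$$

Lemma 5.2 now gives

$$
\|\widehat\mu-\mu\|\le(1+O(\varepsilon))(r_{\rm tr}+r')+O(\varepsilon^{-52})\min\{r_{\rm tr},r'\}.
$$

The total failure probability is at most $e^{-k}(1+1/(2\varepsilon))\le\delta$. Because $\|\Sigma\|\le\operatorname{Tr}\Sigma$ and $\delta\le1/2$, we have $r'\le r_{\rm op}+O(\sqrt{\log(1/\varepsilon)})\min\{r_{\rm tr},r_{\rm op}\}$. This proves the error bound.

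Bucketing takes $O(nd)$ operations, and the initialization of Descent takes $\widetilde O(N^2d)$. The number $x$ in Refine is obtained from a Schatten norm of order $\lceil\log_2N\rceil$. What remains is $O(\log N)$ calls to Lemma 5.1, with $N=\varepsilon^{-O(1)}\log(1/\delta)$. ∎

## H The exact Gaussian radius with known moment bounds

*Proof of Theorem 1.2.* Put $k=\log(1/\delta)$, $r=T/\sigma^2$, $\bar S=S/\sigma^2$ and $z_t=(X_t-x_0)/(\sigma\sqrt n)$. Let $\beta=\sqrt{c_0r/(2k)}$ and $u=3\beta/2$. Starting from $B_0=uI$, set

$$
\widetilde B_t=B_{t-1}+I/n,\qquad\zeta_t=z_t^\top\widetilde B_t^{-1}z_t,\qquad w_t=\frac1{1+\zeta_t},\qquad B_t=\widetilde B_t-w_tz_tz_t^\top\succ0 .
$$

The estimator is $\widehat\mu=x_0+\frac1n\sum_tw_t(X_t-x_0)$. Write $\Delta=\sqrt n(\widehat\mu-\mu)/\sigma$ and $V=\sum_tw_tz_tz_t^\top$. Since $B_n\succ0$, we have $V\prec(1+u)I$.

*A supermartingale.* Delyon's inequality [Del09] states that $e^{y-y^2/6}\le1+y+y^2/3$ for all real $y$. Combining it with Bernoulli's inequality gives

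$$(1+\zeta_t)\,e^{w_t(y-y^2/6)}\le1+\zeta_t+y+y^2/3.$$

Take $y=\langle\theta,z_t\rangle$, and let $\bar\zeta_t=\operatorname{Tr}(\bar S\widetilde B_t^{-1})/n$ be the conditional mean of $\zeta_t$. Successive conditioning shows that for every $\theta\in\mathbb R^d$,

$$
\mathbb E\exp\Big(\langle\theta,\Delta\rangle-\theta^\top\big(\tfrac16V+\tfrac13\bar S\big)\theta+\sum_t\big(\log(1+\zeta_t)-\bar\zeta_t\big)\Big)\le1. \tag{16}
$$

*The barrier term.* Let $u_t=u+t/n$, so that $\widetilde B_t\preceq u_tI$. The map $x\mapsto\log(1-v/x)$ is concave for $x>v\ge0$, and $\bar S\preceq I$. Hence

$$
\log\det\frac{\widetilde B_t}{u_t}-\log\det\frac{B_{t-1}}{u_{t-1}}\ge\frac1n\operatorname{Tr}\big(\widetilde B_t^{-1}-u_t^{-1}I\big)\ge\bar\zeta_t-\frac r{nu_t}.
$$

Also $\det\widetilde B_t=(1+\zeta_t)\det B_t$. Telescoping gives

$$
\sum_t\big(\log(1+\zeta_t)-\bar\zeta_t\big)\ge-\log\det\Big(I-\frac V{1+u}\Big)-r\log\Big(1+\frac1u\Big)\ge\frac{\operatorname{Tr}V}{1+u}-r\log\Big(1+\frac1u\Big).
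$$

*A Gaussian mixture.* Let $b=\frac23+\frac\beta2$. Average (16) over $\theta\sim\mathcal N(0,(bI-\frac23\bar S)^{-1})$. The factor that depends on $\theta$ integrates to

$$
\det\big(I-\tfrac2{3b}\bar S\big)^{1/2}\det\big(I+\tfrac1{3b}V\big)^{-1/2}\exp\Big(\tfrac12\Delta^\top\big(bI+\tfrac13V\big)^{-1}\Delta\Big).
$$

By concavity of the logarithm, the first factor is at least $(1+\frac4{3\beta})^{-r/2}$. The second is at least $\exp(-\operatorname{Tr}V/(1+u))$, since $6b\ge1+u$. Finally, $bI+\frac13V\preceq(1+\beta)I$. By Markov's inequality, with probability at least $1-\delta$,

$$
\|\Delta\|^2\le(1+\beta)\big(2k+rf(\beta)\big),\qquad f(\beta)=\log\Big(1+\frac4{3\beta}\Big)+2\log\Big(1+\frac2{3\beta}\Big).
$$

The function $\beta f(\beta)$ is increasing and bounded by $8/3$, and its value at $\beta=1/5$ is below $0.994$. If $r\le2k/25$, then $c_0=1$ and $\beta\le1/5$. So in both cases $f(\beta)\le c_0/\beta$, and

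$$\|\Delta\|^2\le(1+\beta)(2k+c_0r/\beta)=\big(\sqrt{2k}+\sqrt{c_0r}\big)^2.\qquad∎$$
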